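\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tab}{t_{\mathrm{ab}}}

\title{Cutoff at the entropic time for the random walk on upper triangular matrices over $\Z/p\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the lazy walk on $n\times n$ uni-upper triangular matrices modulo a prime $p$ in which a random row is added to, or subtracted from, the row above it. We prove that it has cutoff whenever $n$ and $p$ tend to infinity, at time
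$\max\{n^2\log p/h,\ p^2n\log n/(2\pi^2)\}$.
Here $h$ is the entropy per move of the same walk over the integers. In particular, for $p=o(\sqrt n)$ the walk mixes at the earliest time that its entropy allows.
\end{abstract}

\section{Introduction}

Let $p$ be a prime, let $\F=\Z/p\Z$, and let $G_n(p)$ be the group of $n\times n$ upper triangular matrices over $\F$ with unit diagonal. One step of the walk chooses $i\in\{2,\dots,n\}$ uniformly and adds $a$ times row $i$ to row $i-1$, where $a=1,-1,0$ with probabilities $\frac14,\frac14,\frac12$. Let $t_{mix}(\eps)$ be the first time at which the total variation distance from the uniform measure is at most $\eps$.

The mixing time involves a constant that does not depend on $p$. Run the walk over $\Z$ in continuous time, so that each row is added to or subtracted from the row above at total rate one. Let $\bar X^{(n)}_t$ be its position when started from the identity. With $H$ denoting Shannon entropy, set
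\[
h=\lim_{t\to\infty}\ \lim_{n\to\infty}\ \frac{H(\bar X^{(n)}_t)}{nt}.
\]
By Lemma \ref{rate}, the limits exist and $0<h<\infty$.

\begin{theorem}\label{main}
Let $p=p(n)$ be any sequence of primes tending to infinity. For every $\eps\in(0,1)$,
\[
t_{mix}(\eps)=(1+o(1))\max\Big\{\frac{n^2\log p}{h},\ \frac{p^2n\log n}{2\pi^2}\Big\}.
\]
\end{theorem}

The second term is the mixing time of the superdiagonal, which is the abelianization of the walk. The two terms cross at $p\sim\pi\sqrt{n/h}$. The main work concerns the first term. It rests on the following theorem: to leading order, reduction modulo $p$ loses no entropy until the group is full.

\begin{theorem}\label{entropy}
Let $p\to\infty$ with $p\le n$. If $\tau>0$ is fixed and $t=\tau n\log p/h$, then
\[
H\big(\bar X^{(n)}_t \bmod p\big)=\big(\min\{\tau,\tfrac12\}+o(1)\big)\,n^2\log p .
\]
\end{theorem}

We do not treat bounded or composite moduli, and we do not know a closed form for $h$.

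For fixed $n$, Diaconis and Saloff-Coste \cite{DSC} showed that the mixing time has order $p^2$. Bounds for growing $n$ were found by Stong \cite{Stong}, by Arias-Castro, Diaconis and Stanley \cite{ADS}, and by Nestoridi \cite{N}. Peres and Sly \cite{PS} obtained the order $n^2$ for $p=2$. Our starting point is the bound $O(p^2n\log n+n^2e^{C\sqrt{\log p}})$ of Nestoridi and Sly \cite{NS}, which builds on the estimates of Diaconis and Hough \cite{DH} for single entries.

For $p=2$, cutoff was proved for one column by Ganguly, Lubetzky and Martinelli \cite{GLM}, and for finitely many columns by Ganguly and Martinelli \cite{GM}. Cutoff on the whole group has been established for random generators \cite{HO} and for conjugacy-invariant walks \cite{Huang}. Hermon, Huang and Salez \cite{HHS} study cutoff on general nilpotent groups by comparison with the abelianization. When $p=o(\sqrt n)$, our walk mixes much later than its abelianization. The closest analogues in that range are the entropic cutoffs of Eberhard and Varj\'u \cite{EV} and Breuillard and Varj\'u \cite{BV} for affine walks, which hold for most moduli or multipliers. Here the generators are fixed and there are no exceptional primes.

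As in \cite{PS,NS}, we add rows at the top of the matrix and use that the top row is linear in its own signs once the history of the lower rows is known. Section \ref{own} finds the exact rate at which the top row gains entropy in this way. This alone would give twice the correct time. The missing entropy lies in the part of the lower history that cannot be recovered from the final lower rows. In Sections \ref{comb} and \ref{growthproof} we attach a subspace to this hidden randomness. New rows are nearly uniform along the subspace, and their own randomness acts on the quotient. The resulting differential inequality gives Theorem \ref{entropy}. Section \ref{tvproof} passes from entropy to total variation.

\section{Preliminaries}

We work in continuous time. Place a rate $1$ Poisson clock, called clock $j$, between coordinates $j$ and $j+1$. Mark its rings with independent uniform signs. We call the rings and signs the \emph{noise} of the clock. A ring of clock $j$ with sign $a$ stands for the matrix $I+aE(j,j+1)$, where $E(j,j+1)$ is a matrix unit.

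Let $X(s,t)$ be the product over $\F$ of the rings in $(s,t]$, with the earliest on the left, and let $X_t=X(0,t)$. By time reversal, $X_t$ has the law of the continuous time walk. Write $d_n(t)$ for its total variation distance from uniform, and put
\[
T=n\log p,\qquad \psi(z)=1-\cos\frac{2\pi z}{p},\qquad \tab=\frac{\log n}{2\psi(1)}\sim\frac{p^2\log n}{4\pi^2}.
\]

\begin{theorem}\label{mainc}
Let $p\to\infty$ and $t_n=\max\{T/(2h),\tab\}$. For every $\eps\in(0,1)$ we have $d_n((1-\eps)t_n)\to1$ and $d_n((1+\eps)t_n)\to0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the rate $1$ continuous time versions of a sequence of irreducible chains have cutoff at times $s_n\to\infty$. Then their $\frac12$-lazy versions have cutoff at $2s_n$ \cite[Theorem 3.1]{CS}. Apply this with $s_n=(n-1)t_n$.
\end{proof}

From now on $p$ is odd, $n$ is large, and $c,C$ are positive absolute constants whose values may change. We omit integer parts where they do not matter. The \emph{atoms} of a law are the masses of single points.

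The \emph{row process} started from $v$ is $vX(0,s)$. At a ring of clock $j$ it adds $\pm v(j)$ to $v(j+1)$. The \emph{column process} is $X(s,t)y$, run backwards in $s$. Reversing time and the order of the coordinates exchanges the two, so each statement about rows has a counterpart for columns.

When the coordinates are numbered $0,1,\dots,k$, the \emph{top row} means entries $1,\dots,k$ of row $0$, and the \emph{lower block} is the submatrix on coordinates $1,\dots,k$. We allow $k=\infty$. The top row of $X_t$ is
\begin{equation}\label{toprow}
\sum_{s\le t}a_s\,e_1X(s,t),
\end{equation}
where the sum is over the rings of clock $0$ and the $a_s$ are their signs.

Write $e(z)=e^{2\pi iz/p}$. For a deterministic $\F$-valued function $f$, a sum over the rings of one clock satisfies
\begin{equation}\label{fourier}
\E\, e\Big(\sum_s a_sf(s)\Big)=\exp\Big(-\int\psi(f(s))\,ds\Big).
\end{equation}
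If $f\neq0$ on a set of measure $N$, then by Fourier inversion and Jensen's inequality the atoms of the sum are at most
\begin{equation}\label{LO}
\frac1p\sum_{\lambda\in\F}e^{-N\psi(\lambda)}\le\frac1p+\frac C{\sqrt N}.
\end{equation}

For a discrete variable $A$, let $\iota(A\mid\cF)$ be $-\log\P(A=a\mid\cF)$ evaluated at $a=A$. Its mean is $H(A\mid \cF)$. For $\cF\subset\cF'$ and a finite set $\mathcal A$, we have the standard bounds
\begin{equation}\label{info}
\begin{aligned}
\P\big(\iota(A\mid\cF')>\iota(A\mid\cF)+x\big)&\le e^{-x},\\
\P\big(A\in\mathcal A,\ \iota(A\mid\cF)>\log|\mathcal A|+x\big)&\le e^{-x}.
\end{aligned}
\end{equation}
We also use Gibbs' inequality: $H(A\mid\cF)\le-\E\log Q(A)$ for every $\cF$-measurable sub-probability measure $Q$.

\subsection{The entropy rate and the lower bound}

Consider the path that moves from $j$ to $j+1$ whenever clock $j$ rings. In time $L$ it makes a Poisson$(L)$ number of moves, and nothing in the row process travels faster. Let $\rho$ be its position at time $L$ when started from $0$. Then the top row of $\bar X_L$ is supported on $[1,\rho]$. Its entries are at most $2^N$ in absolute value, where $N$ counts the rings of clocks $0,\dots,\rho-1$. All moments of $\rho$ and $N$ are bounded by polynomials in $L$. In particular, this row has finite entropy.

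\begin{lemma}\label{rate}
The differences $\Delta_k(L)=H(\bar X_L^{(k+1)})-H(\bar X_L^{(k)})$ converge as $k\to\infty$ to a finite limit $H_\infty(L)$, and $H(\bar X^{(k)}_L)\le kH_\infty(L)$. Moreover $H_\infty(L)/L\to h\in(0,\infty)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $r$ and $Y$ be the top row and lower block of the infinite matrix $\bar X_L$. Then $\Delta_k(L)$ is the entropy of the first $k$ entries of $r$ given the $k\times k$ corner of $Y$. Since $H(r)<\infty$, it converges to $H(r\mid Y)$.

Disjoint diagonal blocks are independent, so $H(\bar X_L^{(k)})$ is superadditive in $k$. This gives the stated inequality. The function $H_\infty$ is increasing and subadditive, so $h$ exists and is finite. By \cite[Theorem 1]{PS}, $\bar X^{(k)}_{Ck}\bmod2$ is within distance $\frac14$ of uniform. Hence $H_\infty(Ck)\ge ck$, and $h>0$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{mainc}]
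Fix $L$ with $H_\infty(L)\le(1+\eps/2)hL$. A product of $N$ rings is determined by the sign sequences of the clocks and the interleavings of neighbouring clocks. So there are at most $C^{N+n}$ such products, and \eqref{info} gives $\E\,\iota(\bar X^{(n)}_L)^2=O(n^2)$.

Let $t=(1-\eps)T/(2h)$, and write $X_t$ as a product of $t/L$ independent factors. By Chebyshev's inequality, with high probability $X_t$ lies in a fixed set of size at most $\exp((1-\eps/3)nT/2)=o(|G_n(p)|)$.

Next let $t=(1-\eps)\tab$. The superdiagonal entries are independent simple random walks on $\F$. The statistic $\sum_i\cos(2\pi X_t(i,i+1)/p)$ has mean $(n-1)n^{-(1-\eps)/2}\gg\sqrt n$ and variance at most $n$. Under the uniform measure it has mean $0$ and variance at most $n$. Thus $d_n(t)\to1$ in both cases.
\end{proof}

\subsection{The induction inequality}

Let $H_k(t)$ be the entropy of the $k\times k$ walk modulo $p$ at time $t$. The next proposition says that if extra time produces little entropy, then extra rows produce a lot.

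\begin{proposition}\label{growth}
Let $p\to\infty$ with $p\le n$. Fix $0<\sigma<\tau<\kappa\le1$, and let
\[
k/n\to\kappa,\qquad t=\tau T/h,\qquad t'=(\tau-\sigma)T/h,\qquad D=\lfloor n^{0.02}\rfloor.
\]
There are numbers $x=x_n$ such that
\begin{align}
\frac{H_{k+D}(t)-H_k(t)}{DT}&\ge\kappa-\Big(1-\frac\tau\kappa\Big)x-o(1),\label{rows}\\
\frac{H_k(t)-H_k(t')}{\sigma nT}&\ge x-\sigma-o(1).\label{time}
\end{align}
\end{proposition}

\begin{proposition}\label{tv}
There is a constant $C_0$ such that the following holds when $p\to\infty$ and $t\ge(1+\eps)\tab$, with $\eps>0$ fixed.
\begin{enumerate}
\item[(a)] If $p\ge C_0\sqrt n$, then $d_n(t)\to0$.
\item[(b)] If $p\le C_0\sqrt n$ and $H_n(t-3\eps T)=\log|G_n(p)|-o(nT)$, then $d_n(t)\to0$.
\end{enumerate}
\end{proposition}

We deduce the theorems before proving these propositions.

\begin{proof}[Proof of Theorem \ref{entropy}]
Put $f_n(\kappa,\tau)=H_{\lceil\kappa n\rceil}(\tau T/h)/(nT)$ for $\kappa\in[0,1]$. A new row adds entropy between $0$ and $T$. Extra time $s$ adds entropy between $0$ and $nH_\infty(s)$. So every subsequence has a further subsequence along which $f_n$ converges locally uniformly. The limit $f$ is nondecreasing and $1$-Lipschitz in each variable, and $f(1,\tau)\le\min\{\tau,\frac12\}$.

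Eliminate $x$ from \eqref{rows} and \eqref{time}, and sum over $k$ in steps of $D$. The errors are uniform, because the proposition applies to every sequence $k$. For $\sigma<\tau<\kappa<\kappa'\le1$ we get
\[
f(\kappa',\tau)-f(\kappa,\tau)\ge\int_\kappa^{\kappa'}\Big[u-\Big(1-\frac\tau u\Big)\Big(\sigma+\frac{f(u,\tau)-f(u,\tau-\sigma)}\sigma\Big)\Big]du .
\]
Divide by $\kappa'-\kappa$, let $\kappa'\downarrow\kappa$, and then let $\sigma\downarrow0$. Almost everywhere in $\{0<\tau<\kappa<1\}$ we obtain
\[
\partial_\kappa f+\Big(1-\frac\tau\kappa\Big)\partial_\tau f\ge\kappa .
\]
The curves $\tau=(\kappa^2-\kappa_0^2)/(2\kappa)$, $\kappa_0\in(0,1)$, have slope $1-\tau/\kappa$ and smoothly foliate $\{0<\tau<\kappa/2\}$. By Fubini's theorem we may integrate along almost every one of them, from $\kappa=\kappa_0$ to $\kappa=1$. This gives
\[
f\big(1,\tfrac12(1-\kappa_0^2)\big)\ge\tfrac12(1-\kappa_0^2).
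\]
By continuity and monotonicity, $f(1,\tau)=\min\{\tau,\frac12\}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{mainc}]
If $p\ge C_0\sqrt n$, use Proposition \ref{tv}(a). Otherwise Theorem \ref{entropy} gives $H_n(T/(2h))=\log|G_n(p)|-o(nT)$, and we use Proposition \ref{tv}(b) with a sufficiently small $\eps$.
\end{proof}

\subsection{Non-zero coordinates}

We need estimates that hold for all starting vectors at once, with no dependence on $p$. A union bound over vectors would cost a factor $\log p$, so we follow subspaces instead. The computation is G\"artner's transform \cite{Gartner} for the exclusion process.

Let $V$ be a finite-dimensional space of row vectors on coordinates $1,2,\dots$, moving under the row process with generator $\mathcal L$. Let $\F^{[1,x]}$ be the space of vectors supported on $[1,x]$, and put
\[
N(x)=\dim(V\cap\F^{[1,x]}),\qquad u(x)=2^{N(x)}-1,\qquad\Phi=\sum_{x\ge1}2^{-x/2}u(x).
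\]
Only clock $x$ can change $N(x)$. Consider the projection of $V\cap\F^{[1,x+1]}$ onto coordinates $x,x+1$. If it has dimension $0$ or $2$, a ring does not change $N(x)$. If it is the line $\F\times0$, every ring lowers $N(x)$ by one. If it is another line, at most one of the two signs raises $N(x)$ by one, since $p$ is odd. In every case,
\[
\mathcal Lu(x)\le u(x-1)-\tfrac32u(x)+\tfrac12u(x+1).
\]
Since $u(0)=0$, summation gives
\begin{equation}\label{drift}
\mathcal L\Phi\le-\gamma\Phi,\qquad\gamma=\tfrac32-\sqrt2>0.085 .
\end{equation}

\begin{lemma}\label{clear}
Let $w\ge1$ be an integer, and let $s_1,s_2,\dots$ be stopping times with $s_{i+1}\ge s_i+50w$. Call a finite $s_i$ \emph{clear} if
\[
\F^{[1,w]}\cap\sum_{i'<i}\F^{[1,w]}X(s_{i'},s_i)=0.
\]
The probability that $s_i$ is finite and not clear is at most $2^{-w}$. For any $t$, the spaces $\F^{[1,w]}X(s_i,t)$ with $s_i\le t$ clear are linearly independent.
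\end{lemma}

\begin{proof}
Start from $V=0$ and add $\F^{[1,w]}$ to $V$ at each $s_i$. An addition replaces $\Phi$ by at most $2^w(\Phi+3)$. Let $m_i$ be the expectation of $\Phi\,1_{\{s_i<\infty\}}$ just before the $i$-th addition. By \eqref{drift} and optional stopping,
\[
m_{i+1}\le e^{-50\gamma w}2^w(m_i+3)\le2^{-5w}(m_i+3).
\]
Hence $m_i\le4\cdot2^{-5w}$. If $s_i$ is not clear, then $\Phi\ge2^{-w/2}$, and Markov's inequality applies. The last assertion follows from the definition.
\end{proof}

Call a coordinate \emph{active} on a set of times $J$ if it is non-zero on a subset of $J$ of measure at least $|J|/25$.

\begin{lemma}\label{active}
Let $J$ be a deterministic union of $m$ intervals. With probability at least $1-4\cdot12^m2^\ell e^{-|J|/25}$, the following holds simultaneously for all non-zero $v\in\F^\ell$: coordinate $\ell$ of the row process started from $v$ is active on $J$.
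\end{lemma}

\begin{proof}
Start from $V=\F^\ell$ at the beginning of $J$. At the points of an independent rate $1$ Poisson process on $J$, replace $V$ by $V\cap\{v(\ell)=0\}$. Restrict the sum defining $\Phi$ to $x\le\ell$, so that initially $\Phi\le4\cdot2^{\ell/2}$.

During $J$ we have $\mathcal Lu(\ell)=u(\ell-1)-u(\ell)$, and \eqref{drift} still holds. Between the intervals of $J$, the value $u(\ell)$ is constant and $\mathcal L\Phi\le-\gamma\Phi+2^{-\ell/2}u(\ell)$. So each such pause multiplies $\E\Phi$ by at most $1/\gamma<12$. Therefore the final space is non-zero with probability at most $4\cdot12^m2^\ell e^{-\gamma|J|}$.

If some $v\ne0$ violates the conclusion, then given the noise it survives with probability at least $e^{-|J|/25}$. Since $\gamma>2/25$, the lemma follows.
\end{proof}

\subsection{Large coordinates}

Write $\|\cdot\|$ for the distance to $0$ in $\mathbb R/\Z$.

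\begin{lemma}\label{amplify}
Let $f$ be a deterministic step function with values in $\mathbb R/\Z$, with $\|f\|\ge\theta>0$ on a set of measure $N$. Let $g$ start anywhere and jump by $\pm f(s)$ at the rings of a clock. For $A\ge2$, except with probability $Ce^{-cN/A^2}$, we have $\|g\|\ge\min\{A\theta,1\}/100$ on a set of measure at least $N/25$.
\end{lemma}

\begin{proof}
Put $r=\min\{A\theta,1\}/100$. Let $J$ be a set of times before $s$, of measure $A^2$, on which $\|f\|\ge\theta$. We claim that $\|g(s)\|\ge r$ with probability at least $\frac13$, given the noise outside $J$.

Suppose first that $\|f\|\ge2r$ on a subset of $J$ of measure $1$, and condition on the noise outside that subset. The subset contains no ring with probability $1/e$, and exactly one ring with probability $1/e$. One of these two events forces $\|g(s)\|\ge r$.

Otherwise $\theta\le\|f\|<2r$ on a subset of measure $A^2-1$. Take $\xi=\lfloor1/(8r)\rfloor\ge1/(9r)$. As in \eqref{fourier},
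\[
|\E e^{2\pi i\xi g(s)}|\le\exp\big(-8\xi^2\theta^2(A^2-1)\big)\le0.1 .
\]
If $\|g(s)\|<r$, then $\cos(2\pi\xi g(s))\ge0.7$. So this event has probability at most $0.65$, which proves the claim.

Now cut $\{\|f\|\ge\theta\}$ into $\lfloor N/(2A^2)\rfloor$ consecutive pieces of measure $2A^2$. Given the past, the second half of each piece contributes at least $A^2/3$ in expectation to the measure of $\{\|g\|\ge r\}$. It never contributes more than $A^2$. The Azuma--Hoeffding inequality finishes the proof.
\end{proof}

Let $D_0=1001$. The next statement plays the role that the estimate of Diaconis and Hough \cite{DH} plays in \cite{NS}.

\begin{corollary}\label{local}
Let $p\le n$, and run the row process on an interval from any vector. Condition on the clocks before coordinate $j$, and suppose that this coordinate is non-zero for a total time $N\ge n^{0.009}$.
\begin{enumerate}
\item[(a)] For $\lambda\ne0$ and $D_0\le i\le10D_0$, we have $\int\psi(\lambda v_s(j+i))\,ds\ge cN$, except with probability $C\exp(-cNn^{-0.002})$.
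\item[(b)] The final values of coordinates $j+D_0+1,\dots,j+10D_0$ have joint atoms at most $2p^{-9D_0}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma \ref{amplify} $i$ times to the coordinates of $\lambda v/p$, starting from $\theta=1/n$ and using $A=n^{0.001}$. For (b), take a non-trivial character and apply \eqref{fourier} to the last coordinate that it involves. By (a), its Fourier coefficient is at most $\exp(-n^{0.005})$ in absolute value.
\end{proof}

\section{The entropy of the top row}\label{own}

We show that the top row gains entropy at the full rate $h$, even given the lower block and the whole noise of the distant clocks. We use a small fraction of the time as \emph{buffers}. Their noise is revealed, and it prevents contributions made at different times from cancelling.

\subsection{Infinitely many columns}

\begin{lemma}\label{infinite}
For every $\eps>0$ there is $M$ such that the following holds for $S\ge M$ and $p\ge M$. Let $r$ be the top row of the infinite matrix $X_S$. There is a $\sigma$-algebra $\cG$, generated by functions of the noise in $[0,S]$, which determines the lower block and the noise of all clocks $j>M$, and for which
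\[
\P\big(\iota(r\mid\cG)\ge(h-\eps)S\big)\ge1-\eps .
\]
\end{lemma}

\begin{proof}
It is enough to obtain errors that tend to $0$ with $\eps$, and we take $\eps<\min\{h,1\}$. We choose, in this order, $A$ large, $\delta$ small, and integers $L$, $M_0$, $M$ large.

\emph{Step 1: the $\sigma$-algebra.} Fill $[0,S]$ with $\Lambda$ \emph{slices} of length $L$, separated and flanked by $\Lambda+1$ buffers of length $\eps L$, leaving a remainder of length at most $2L$. Let $\mathcal R$ be the set of integer vectors supported on $[1,10L]$ with entries at most $2^{L^3}$ in absolute value. For $M$ large, reduction modulo $p$ is injective on $\mathcal R$.

In a given slice, let $j$ be the largest index in $[1,M_0]$ whose clock does not ring. The \emph{record} of the slice consists of four items: $j$, the noise of the clocks after $j$, the lower block of the slice's product over $\Z$, and the top row of that product if it is not in $\mathcal R$. If there is no such $j$, we record all the noise. Let $r_l$ be the top row of the $l$-th slice, or $0$ if that row has been recorded. Let $\mu_l$ be the law of $r_l$ given the record, and put $\iota_l=-\log\mu_l(r_l)$.

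Given $j$, the clocks before $j$ have their original law. So the first three items leave the top row with entropy $\Delta_j(L)$. The fourth is present with probability $O(e^{-cL})$, and its entropy is $o(1)$ as $L\to\infty$ by the bounds preceding Lemma \ref{rate}. By that lemma and \eqref{info}, the i.i.d.\ variables $\iota_l$ satisfy
\begin{equation}\label{iota}
|\E\iota_l-hL|\le\eps L,\qquad\E\iota_l^2\le CL^8 .
\end{equation}

Let $\cG$ be generated by the records and all the noise outside the slices. Given $\cG$, the sequence $\mathbf r=(r_l)$ has law $\mu=\prod_l\mu_l$. Up to a $\cG$-measurable vector, $r$ equals $\sum_lr_lQ_l$, where $Q_l$ is the lower block of the product after slice $l$.

\emph{Step 2: distant sequences rarely give the same row.} Let $w=\lfloor\eps L/100\rfloor$. The \emph{seed} of a buffer is the noise of clocks $1,\dots,10L+w$ during it. Divide the buffers into $1500$ classes according to their index modulo $1500$. Call a buffer \emph{good} if the following hold.
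\begin{enumerate}
\item[(i)] The path started from coordinate $10L+w+1$ does not pass $30L$ during the buffer.
\item[(ii)] For every starting vector whose first non-zero coordinate is some $j\le10L$, coordinates $j,\dots,j+w-1$ are active on the buffer.
\item[(iii)] Its end is clear, when Lemma \ref{clear} is applied with window $30L$ to the ends of the buffers in its class.
\end{enumerate}
By Lemmas \ref{clear} and \ref{active}, each buffer is good with probability tending to $1$ as $L\to\infty$. Let $\cE$ be the $\cG$-measurable event that at most $\delta\Lambda/6000$ buffers are not good. Then $\P(\cE)\ge1-\delta/2$.

Let $G$ be the lower block of a buffer's product, and suppose that $v$ has a non-zero coordinate in $[1,10L]$. Applying \eqref{LO} to $w$ successive coordinates gives, for every $z$,
\begin{equation}\label{beta}
\P\big(vG=z\text{ and (ii) holds}\big)\le\beta:=\Big(\frac1p+\frac C{\sqrt{\eps L}}\Big)^w .
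\end{equation}
This uses only the randomness of the seed. Note that $L^{-1}\log(1/\beta)\to\infty$ as $L\to\infty$ with $p\ge L$.

Condition on the records, and fix sequences $\mathbf r,\mathbf r'$ that differ in at least $\delta\Lambda$ places. We claim that
\begin{equation}\label{collision}
\P\Big(\sum_l(r_l-r_l')Q_l=0,\ \cE\Big)\le1500\cdot2^{\Lambda+1}\beta^{\delta\Lambda/6000}\le e^{-3hL\Lambda}.
\end{equation}
The sum is the final value of a row process that starts from $0$ and receives $r_l-r'_l$ at the end of slice $l$. Let $v_b$ be its value on entering buffer $b$. Call $b$ \emph{live} if $v_b$ has a non-zero coordinate in $[1,10L]$. If $r_l\ne r_l'$, one of the two buffers next to slice $l$ is live. So on $\cE$ some class contains at least $\delta\Lambda/6000$ buffers that are both live and good.

Fix a class. Changing the seed of a buffer satisfying (i) changes the image of any vector by an element of $\F^{[1,30L]}$. Consider the space $V$ in the proof of Lemma \ref{clear}. The change affects neither $\dim V$ before the addition nor $V$ after it. It therefore does not affect which buffers of the class are clear.

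Let $\mathcal B$ be the set of buffers of the class satisfying (i) and (iii). Condition on everything except their seeds. By the last paragraph, these seeds are still independent and have their original law. Let $G_b^0$ be the product in buffer $b\in\mathcal B$ with its seed erased. Let $Q^0_b$ be the product after $b$ with all these seeds erased. The final value is a known vector plus
\[
\sum_{b\in\mathcal B}v_b(G_b-G^0_b)\,Q_b^0,\qquad\text{where } v_b(G_b-G_b^0)\in\F^{[1,30L]}.
\]
The spaces $\F^{[1,30L]}Q^0_b$ are linearly independent. So the final value vanishes only if each $v_b(G_b-G^0_b)$ takes a prescribed value. Reveal the seeds in order of time and apply \eqref{beta} at each live good buffer. Summing over the possible sets of such buffers and over the classes proves \eqref{collision}.

Now let $\mathbf r'$ be a conditionally independent copy of $\mathbf r$ given $r$ and $\cG$. By \eqref{iota}, $\mu(\mathbf r)\ge e^{-2hL\Lambda}$ with probability tending to $1$ as $\Lambda\to\infty$. On that event, the conditional law of $\mathbf r'$ is at most $e^{2hL\Lambda}\mu$, restricted to the sequences giving the same $r$. Averaging \eqref{collision}, we see that $\mathbf r$ and $\mathbf r'$ differ in at least $\delta\Lambda$ places with probability at most $\delta$. So they differ in at most $2\delta\Lambda$ places on average.

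\emph{Step 3: recovering the sequence.} Call slice $l$ \emph{heavy} if $\iota_l>AL$. This has probability at most $2h/A$. A heavy slice is \emph{isolated} if none of the previous $1500$ slices is heavy. Apply Lemma \ref{clear}, with window $10L$, to the ends of the isolated heavy slices. Let $\mathcal N$ be the set of heavy slices that are not isolated or not clear. By independence, \eqref{iota} and Cauchy--Schwarz,
\[
\E\sum_{l\in\mathcal N}\iota_l\le\Lambda\cdot2hL\cdot\frac{3000h}A+\Lambda\big(CL^82^{-10L}\big)^{1/2}\le\eps L\Lambda .
\]
Given $r$, $\cG$ and $\mathbf r'$, we describe $\mathbf r$ as follows. First give the set of heavy slices, and the set of other slices at which $\mathbf r$ and $\mathbf r'$ differ. At each slice of the second set give $r_l$, for which there are at most $e^{AL}$ choices. Then give $r_l$ for $l\in\mathcal N$. The remaining heavy slices are clear, so their values are determined by $r$. Gibbs' inequality yields
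\[
H(\mathbf r\mid r,\cG)\le\Lambda\log4+2\delta AL\Lambda+\eps L\Lambda\le2\eps L\Lambda .
\]
Finally, $\iota(r\mid\cG)=\sum_l\iota_l-\iota(\mathbf r\mid r,\cG)$. The law of large numbers and Markov's inequality show that this is at least $(h-O(\sqrt\eps))S$ with probability $1-O(\sqrt\eps)$.
\end{proof}

\subsection{The $\ell^2$ bound}

We now return to finitely many columns. We also restrict the top row to a subspace, which may depend in any way on the distant clocks.

\begin{proposition}\label{ownprop}
Let $p\to\infty$ with $p\le n$, and let $t=\tau T/h$ with $\tau>0$ fixed. Let $r$ and $Y$ be the top row and lower block of $X_t$ on coordinates $0,\dots,k$, where $k\le2n$. Let $\cD$ be generated by the noise of the clocks $j\ge n^{0.015}$ and by auxiliary variables independent of all the noise.

Let $K$ be a $\cD$-measurable space of column vectors supported on the coordinates $j\ge n^{0.015}$, and let $r_K$ be the restriction of $y\mapsto ry$ to $K$. If $\sigma(K)\subset\cF\subset\sigma(\cD,Y)$, then with high probability
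\[
\iota(r_K\mid\cF)\ge\min\{\tau T,\ \dim K\log p\}-o(T).
\]
\end{proposition}

\begin{proof}
Fix a small $\eps>0$, and let $S=n^{0.01}$ and $w=\lfloor\eps S/100\rfloor$. Divide $[0,t]$ into $\Lambda\sim t/((1+2\eps)S)$ periods and a remainder. Each period consists of an interval of length $S$ followed by two buffers of length $\eps S$. Let $r_l$ be the top row of the product over the $l$-th interval, and let $\bar r_l$ be its first $2S$ entries. Let $G_l$ and $G_l'$ be the lower blocks of the products over the two buffers.

Let $\cG_l$ be given by Lemma \ref{infinite} for the $l$-th interval. With high probability the top row of the infinite matrix is supported on $[1,2S]$. So by \eqref{info}, the event $\mathcal A_l=\{\iota(\bar r_l\mid\cG_l)\ge(h-2\eps)S\}$ has probability at least $1-2\eps$. Let $\cG$ be generated by $\cD$, the $\cG_l$, the $\mathcal A_l$ and all the noise outside the intervals. Then $\cF\subset\cG$, and the $r_l$ are independent given $\cG$. For a column vector $y$,
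\[
\big|\E[e(ry)\mid\cG]\big|=\prod_l|\phi_l(y)|,\qquad\phi_l(y)=\E[e(r_lG_lG'_lz_l)\mid\cG],
\]
where $z_l$ is the value at the end of period $l$ of the column process started from $y$ at time $t$.

Call period $l$ \emph{good for $y$} if the following hold.
\begin{enumerate}
\item[(i)] $\mathcal A_l$ occurs and $\P(\mathcal A_l\mid\cG_l)\ge\frac12$.
\item[(ii)] For every starting row vector whose first non-zero coordinate is some $j\le2S$, coordinates $j,\dots,j+w-1$ are active on the first buffer.
\item[(iii)] For the column process of $y$, all but at most $w/(1000D_0)$ of the coordinates in $[1,2S+w]$ are active on the second buffer.
\end{enumerate}
Condition (i) fails with probability at most $6\eps$, independently over $l$. Condition (ii) fails with probability $o(1)$ by Lemma \ref{active}. For (iii), fix a small $\delta>0$. Apply Lemma \ref{active} to each coordinate in $[1,2S+w]$ and each union of $\delta\Lambda$ second buffers. The total failure probability is at most
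\[
C^{\Lambda+n}e^{-\delta\eps S\Lambda/25}=o(1),
\]
because $S\Lambda\asymp T\gg n+\Lambda$. So for every non-zero $y\in K$, each of these coordinates is inactive in fewer than $\delta\Lambda$ second buffers. If $\delta$ is small enough, (iii) then fails in at most $\eps\Lambda$ periods. Hence the $\cG$-measurable event
\[
\cE=\{\text{every non-zero }y\in K\text{ has at least }(1-9\eps)\Lambda\text{ good periods}\}
\]
has high probability.

Condition on $\cD$, on all the $\cG_{l'}$ and $\mathcal A_{l'}$, and on the noise outside the intervals after period $l$. We claim that
\begin{equation}\label{oneperiod}
\E\big[|\phi_l(y)|^2;\ l\text{ is good for }y\big]\le2e^{-(h-2\eps)S}+p^{-0.3w}\le3e^{-(h-2\eps)S}.
\end{equation}
The second inequality holds because $p\to\infty$. For the first, write $|\phi_l(y)|^2$ as the average of $e(dG_lG_l'z_l)$ over the difference $d$ of two conditionally independent copies of $r_l$. By (i), $d$ vanishes on $[1,2S]$ with probability at most $2e^{-(h-2\eps)S}$.

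Otherwise, let $j\le2S$ be the first non-zero coordinate of $d$, and put $J=[j,j+w-1]$, $v=dG_l$ and $z=G'_lz_l$. Condition also on the clocks $j+w-1,j+w,\dots$ in the second buffer. The vector $v$ vanishes before $J$, and $z$ is now known after $J$. Thus $e(vz)$ is $e(v_Jz_J)$ times a function of the first buffer of modulus one.

Cut $J$, apart from one end coordinate, into groups of $10D_0$ coordinates. Apply Corollary \ref{local}(b) successively to the groups whose input coordinate is active. For $v$, under (ii), these are all the groups. For $z$, under (iii), they are at least $98\%$ of the groups, and there are at most $2^w$ choices for which ones. So the law of $v_J$ restricted to (ii), and the law of $z_J$ restricted to (iii), have atoms at most $4^wp^{-0.88w}\le p^{-0.8w}$.

These two sub-probability measures therefore have $\ell^2$ norms at most $p^{-0.4w}$. The two buffers are independent, and the matrix $(e(vz))_{v,z\in\F^w}$ has norm $p^{w/2}$. The expectation for this $d$ is thus at most $p^{-0.3w}$ in absolute value, which proves \eqref{oneperiod}.

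Now reveal the periods from last to first, and sum over the possible sets of good periods. Given $\cD$, Parseval's identity yields
\[
\E\Big[\sum_x\P(r_K=x\mid\cG)^2;\ \cE\Big]\le p^{-\dim K}+2^\Lambda\big(3e^{-(h-2\eps)S}\big)^{(1-9\eps)\Lambda}.
\]
The last term is at most $e^{-(\tau-O(\eps))T}$. Markov's inequality gives the claim for $\cG$ with error $O(\eps)T$, and \eqref{info} transfers it to $\cF$. Since $\eps$ is arbitrary, we are done.
\end{proof}

\section{Random linear combinations}\label{comb}

This section produces the subspace that describes the hidden randomness. For random variables in an abelian group, the Ruzsa distance is
\[
d[A;B]=H(A'-B')-\tfrac12H(A)-\tfrac12H(B),
\]
where $A',B'$ are independent copies of $A,B$. It is symmetric, satisfies the triangle inequality, and does not increase under homomorphisms. Also $|H(A)-H(B)|\le2d[A;B]$; see \cite{GMT}. We use three further results.
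\begin{enumerate}
\item[(A)] \cite[Lemma A.2]{GGMT}, refining \cite{Tao}. For jointly distributed $A,B$, the Ruzsa distance between their conditional laws given $A+B$ has mean at most $3I(A;B)+2H(A+B)-H(A)-H(B)$.
\item[(B)] \cite[Proposition 1.2]{GMT}. If $d[A;A]\le d$, there is a finite non-empty set $S$ with $|S-S|\le4e^{12d}|S|$ whose uniform law is within Ruzsa distance $6d+\log2$ of $A$.
\item[(C)] \cite[Theorem 1.1]{Sanders}. If $|S-S|\le e^u|S|$ with $u\ge1$, then $2S-2S$ contains a coset progression of dimension $O(u^6)$ and size at least $e^{-O(u^7)}|S|$. A coset progression of dimension $m$ is the sum of a subgroup and $m$ arithmetic progressions.
\end{enumerate}

\begin{lemma}\label{subspace}
Let $A$ take values in $\F^k$, with $d[A;A]\le d$. Put $Q=C(1+d)^7\log p$. There is a subspace $W$ with $\dim W\log p\le H(A)+Q$ and $H(A\bmod W)\le Q$.
\end{lemma}

\begin{proof}
Take $S$ from (B) and a coset progression $P$ from (C), and let $W$ be the span of $P$. The Pl\"unnecke--Ruzsa inequality gives $|P|\le|S+P|\le e^{O(1+d)}|S|$. Hence $|W|\le p^{O((1+d)^6)}|S|$. Moreover $S$ meets at most $|S+P|/|P|\le e^{O((1+d)^7)}$ cosets of $W$. Now compare the entropy of $A$ with that of the uniform law on $S$, both in $\F^k$ and in $\F^k/W$.
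\end{proof}

The next lemma reveals a random number of observations, so that the following ones become nearly independent. This device is known as pinning; see \cite{Montanari}.

Put $J=\lfloor n^{0.95}\rfloor$ and $q=\lfloor n^{0.94}\rfloor$, and recall that $D=\lfloor n^{0.02}\rfloor$. Let $U_1,\dots,U_{2J+1}$ be arbitrary random vectors in $\F^k$, where $k\le2n$ and $p\le n$, and let $\cF$ be a $\sigma$-algebra. Independently of these and of each other, choose uniform integers $j\in(J,2J]$ and $m\in(q,2q]$, and uniform vectors $\xi_1,\xi_2,\ldots\in\F^{2J+1}$. Set
\[
V_i=\sum_{r\le j}\xi_i(r)U_r,\qquad\cH=\sigma(\cF,j,m,\xi_1,\dots,\xi_{m+1},V_1,\dots,V_m).
\]

\begin{lemma}\label{extract}
There is a subspace $W$, determined by the conditional law of $V_{m+1}$ given $\cH$, with the following properties.
\begin{enumerate}
\item[(a)] $H(U_{j+1}\bmod W\mid\cH)=o(T)$.
\item[(b)] Let $D'\le D$ and $\mathbf V=(V_{m+2},\dots,V_{m+D'+1})$. Let $N$ take at most $e^{2DT}$ values, and suppose that $(m,\xi)$ is independent of $(\cF,U,j,N)$. Then
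\[
H(\mathbf V\mid\mathbf V\bmod W,\ N,\ \cH,\ \xi)\ge D'\,\E\dim W\log p-o(DT).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All entropies below are conditional on $\cF$, $j$ and the $\xi_i$. By symmetry of the $\xi_i$, the numbers $E_i=H(V_{i+1}\mid V_1,\dots,V_i)$ are nonincreasing. They lie in $[0,2T]$, so
\begin{equation}\label{second}
\E[E_{m-1}-E_{m+1}]=O(T/q).
\end{equation}
Apply (A) to $V_m$ and $V_{m+1}$, given $V_1,\dots,V_{m-1}$. The vector $\xi_m+\xi_{m+1}$ is again uniform, so on average the bound in (A) equals $3(E_{m-1}-E_m)$. The pair $(\xi_m+\xi_{m+1},\xi_m)$ has the law of $(\xi_m,\xi_{m+1})$. By the triangle inequality, the conditional law $\nu$ of $V:=V_{m+1}$ given $\cH$ therefore satisfies
\[
\E\,d[\nu;\nu]=O(T/q)=O(n^{0.06}\log n).
\]
If $d[\nu;\nu]\le n^{0.12}$, take $W$ from Lemma \ref{subspace}. Otherwise, which has probability $o(1)$, take $W=0$. Then
\begin{equation}\label{W}
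H(V\bmod W\mid\cH)=o(T),\qquad\E\dim W\log p\le\E E_m+o(T).
\end{equation}

For any random vector $U$, write $\bar U=U\bmod W$. Then
\[
I(V+U;U)\ge I(\bar V+\bar U;\bar U)\ge H(\bar U)-H(\bar V).
\]
So, conditionally on $\cH$,
\begin{equation}\label{member}
H(\bar U)\le\big[H(V+U)-H(V)\big]+I(V;U)+H(\bar V).
\end{equation}

To prove (a), take $U=U_{j+1}$. By the chain rule, the average over $m$ of the term $I(V;U)$ is at most $2T/q$. For fixed $j$ and $m$, let $F(j,m)=H(V_1,\dots,V_m)$.

Consider $m+1$ uniform combinations of $U_1,\dots,U_{j+1}$. Except with probability $p^{-m-1}$, one of them involves $U_{j+1}$. Row reduction then turns them into $m$ uniform combinations of $U_1,\dots,U_j$, together with $U_{j+1}$ plus a further independent such combination. Hence the bracket in \eqref{member} equals
\[
F(j+1,m+1)-F(j,m+1)+o(1).
\]
Its average over $j$ telescopes and is $O(qT/J)=o(T)$. With \eqref{W}, this proves (a).

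To prove (b), first take $U$ to be a component of $\mathbf V$. The bracket in \eqref{member} has mean zero, and the mutual information is controlled by \eqref{second}. Thus $H(\mathbf V\bmod W\mid\cH)=o(DT)$.

Next let $E_i^N=H(V_{i+1}\mid V_1,\dots,V_i,N)$. These numbers are nonincreasing, and $\sum_i(E_i-E_i^N)\le H(N)\le2DT$. Therefore
\[
H(\mathbf V\mid N,\cH)\ge D'\,\E E^N_{m+D'}\ge D'\big(\E E_m-O(DT/q)\big).
\]
Subtracting the entropy of $\mathbf V\bmod W$ and using \eqref{W} gives (b).
\end{proof}

\section{The proof of Proposition \ref{growth}}\label{growthproof}

Use coordinates $1,\dots,D+k$. Call the last $k$ coordinates, and the clocks between them, the \emph{lower system}. Let $Z$ be its product over $[0,t]$, and let $Y$ be its product over $[t',t]$. Put $D'=D-1-D_0$.

Let $B$ be the submatrix of $X_t$ formed by the first $D'$ rows and the last $k$ columns. As in \eqref{toprow},
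\begin{equation}\label{B}
B=\sum_{s\le t}b_s\,c(s)R(s).
\end{equation}
Here the sum is over the rings of clock $D$, with signs $b_s$. The row vector $R(s)=e_{D+1}X(s,t)\in\F^k$ depends only on the lower system. The column vector $c(s)\in\F^{D'}$ consists of the first $D'$ entries of column $D$ of $X(0,s)$, and it depends only on clocks $1,\dots,D-1$.

\subsection{Uniform coefficients}

We use $[t'-100n,t']$ as a buffer. Divide it into $\Lambda=\lfloor n^{0.96}\rfloor$ equal \emph{blocks}, separated and flanked by $\Lambda+1$ \emph{gaps} of length $n^{0.03}$. The gaps have total length $O(n^{0.99})$. Let $c_r$ be the sum of the increments of $c(s)$ over the first $r$ gaps.

\begin{lemma}\label{coeff}
Given the noise of clocks $1,\dots,D-2$, the law of $(c_1,\dots,c_{\Lambda+1})$ is on average within total variation distance $o(1)$ of uniform.
\end{lemma}

\begin{proof}
The increments over different gaps are conditionally independent. For non-zero $\lambda\in\F^{D'}$, let $v_s$ be the row process started from $\lambda$. By \eqref{fourier}, the Fourier coefficient at $\lambda$ of the increment over a gap is $\exp(-\int\psi(v_s(D-1))\,ds)$, with the integral taken over the gap.

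Apply Lemma \ref{active} to coordinate $D'$, and then Corollary \ref{local}(a). The integral is at least $cn^{0.03}$, except with probability $C\exp(-cn^{0.028})$. There are only $\exp(O(n^{0.02}\log n))$ choices of $\lambda$ and of the gap, so a union bound and Fourier inversion finish the proof.
\end{proof}

Order the blocks by an independent uniform permutation $\pi$, and let $U_r$ be the sum of $b_sR(s)$ over block $\pi(r)$. Let $\cF$ be generated by the following:
\begin{itemize}
\item $Z$ and the noise of the lower system in the buffer;
\item $\pi$ and the noise of clock $D$;
\item the vectors $R(s)$ at the rings of clock $D$ in the gaps.
\end{itemize}
Let $\cH$ and $W$ be given by Lemma \ref{extract}. Let $K$ be the space of column vectors annihilated by $W$. We prove the proposition with
\[
x=\E\dim K/n .
\]
Call $\pi(1),\dots,\pi(j)$ the \emph{used} blocks. Note that $\cH$ does not involve clocks $1,\dots,D-1$.

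\subsection{Adding rows}

\begin{proof}[Proof of \eqref{rows}]
Reduction of $B$ modulo $W$ is understood row by row. Since $\cH$ determines $Z$,
\begin{equation}\label{split}
H_{k+D}(t)-H_k(t)\ge H(B\bmod W\mid\cH)+H(B\mid B\bmod W,\cH).
\end{equation}

A row modulo $W$ is the same as its restriction to $K$. Expand the first term by the chain rule, from the bottom row up. Proposition \ref{ownprop} applies to every row $i\le D-n^{0.015}$. So the first term is at least
\[
D\,\E\min\{\tau T,\dim K\log p\}-o(DT)\ge DT\Big(\frac\tau\kappa x-o(1)\Big).
\]
Here we used $\min\{\tau,u\}\ge\tau u/\kappa$ for $0\le u\le\kappa$.

In the second term, condition also on clocks $1,\dots,D-1$. The terms of \eqref{B} that come from the gaps are then known. For $s$ in block $r$, the difference $c(s)-c_r$ does not involve the noise of clock $D-1$ in the gaps. The same is true of $c(s)$ before the buffer, and of $c(s)-c_{\Lambda+1}$ after it. Up to a known matrix we therefore have
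\[
B=\sum_{r\le j}c_{\pi(r)}U_r+N,
\]
where the $D'\times k$ matrix $N$ depends on that gap noise only through $c_{\Lambda+1}$ and the $c_r$ of the unused blocks.

Condition on $N$ as well. By Lemma \ref{coeff}, at a cost of $o(DT)$ we may take the $c_r$ to be independent and uniform. The $D'$ rows of $\sum_{r\le j}c_{\pi(r)}U_r$ are then combinations of $U_1,\dots,U_j$ with independent uniform coefficients, and these coefficients are independent of $\cH$ and $N$. Fix the remaining noise of the upper clocks and the unused $c_r$, and apply Lemma \ref{extract}(b). The second term of \eqref{split} is at least
\[
D'\,\E\dim W\log p-o(DT)=DT(\kappa-x-o(1)).
\]
Adding the two bounds gives \eqref{rows}.
\end{proof}

\subsection{Adding time}

Write $Y_K$ for the restriction of $y\mapsto Yy$ to $K$.

\begin{lemma}\label{YK}
We have $H(Y_K\mid\cH)=o(nT)$.
\end{lemma}

\begin{proof}
Let $\cH_0$ be obtained from $\cH$ by forgetting the order of the unused blocks and the noise of clock $D$ in them. Given $\cH_0$, these are independent of the lower system, the order is uniform, and the noise has its original law. In particular $W$ is $\cH_0$-measurable.

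For a finite set $\omega$ of signed rings in an unused block, let $\varphi(\omega)\le2T$ be the entropy of $\sum_{s\in\omega}b_sR(s)\bmod W$ under the conditional law given $\cH_0$. Lemma \ref{extract}(a) says that $\E\varphi(\omega)=o(T)$ when $\omega$ is the noise of a clock in a uniformly chosen unused block.

Obtain $\omega'$ from $\omega$ by adding a ring with a uniform sign at a uniform time $s$ of that block. The block lengths tend to infinity, so the laws of $\omega$ and $\omega'$ are at total variation distance $o(1)$. Thus $\E\varphi(\omega')=o(T)$. The conditional entropy of $R(s)\bmod W$ is at most $\varphi(\omega)+\varphi(\omega')$.

The unused blocks cover a fraction $1-o(1)$ of the buffer. So with high probability, $R(s)\bmod W$ has conditional entropy $o(T)$ for all $s$ in a set covering more than $24/25$ of the buffer.

In the buffer we have $R(s)=u(s)Y$, where $u(s)=e_{D+1}X(s,t')$ is $\cH_0$-measurable. By Lemma \ref{active} for columns, with high probability the vectors $u(s)$ from any set of that measure span $\F^k$. Choose $k$ of them that form a basis. The corresponding vectors $R(s)\bmod W$ determine $Y_K$ and have total entropy $o(nT)$.
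\end{proof}

\begin{proof}[Proof of \eqref{time}]
We have $H_k(t)-H_k(t')=H(Y)-H(Y\mid Z)$. Given the product of the lower system over the buffer, its noise there is independent of $(Y,Z)$. That product has entropy $O(n^2)=o(nT)$ by Lemma \ref{rate}. The rest of $\cH$ consists of independent auxiliary variables and, on average, $O(n^{0.99})$ vectors of $\F^k$. Together with Lemma \ref{YK}, this gives
\[
H(Y\mid Z)\le H(Y\mid\cH)+o(nT)\le H(Y\mid K,Y_K)+o(nT).
\]

Let $\iota_i$ be the information $\iota$ of column $i$ of $Y$ given the earlier columns. Let $P$ be the set of indices $i$ that occur as the last non-zero coordinate of a vector of $K$, so that $|P|=\dim K$. Given $K$ and $Y_K$, each column with index in $P$ is determined by the earlier columns. Hence $\exp(-\sum_{i\notin P}\iota_i)$ sums to at most $1$ over the possible values of $Y$. By Gibbs' inequality, $H(Y\mid K,Y_K)\le\E\sum_{i\notin P}\iota_i$, and so
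\[
H_k(t)-H_k(t')\ge\E\sum_{i\in P}\iota_i-o(nT).
\]
Apply Proposition \ref{ownprop} to columns, with time $\sigma T/h$ and the largest subspace allowed there. For each $i\ge\sigma n$ it gives $\iota_i\ge\sigma T-o(T)$ with high probability, uniformly in $i$. The right side is therefore at least $\sigma T(\E\dim K-\sigma n)-o(nT)$.
\end{proof}

\section{The proof of Proposition \ref{tv}}\label{tvproof}

Consider a random matrix on coordinates $0,\dots,k$, where $k<n$. Call it \emph{$(B,\beta)$-flat} if there is an event $\mathcal A$ of probability at least $1-\beta$ such that
\[
\P(\text{top row}=x,\ \mathcal A\mid\text{lower block})\le Bp^{-k}\qquad\text{for all }x.
\]
We first show that a flat top row soon becomes uniform, apart from its first entry. We then show that nearly full entropy makes all the rows flat. Throughout, a prime denotes the lower block of a matrix.

\subsection{From flat to uniform}

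\begin{lemma}\label{smooth}
Let $X$ be $(B,\beta)$-flat, and let $Y$ be an independent copy of $X_s$, where $s\ge C(n+\log p)$. Put $\Theta=\min\{s,\ s^2/(p^2\log(pn))\}$. Condition on $X'$, on the noise of clocks $1,2,\dots$ in $Y$, and on the first entry of the top row of $YX$. Then the other entries of that row are uniform, up to an average total variation error of
\[
\beta+(pn)^{-5}+\big(CpnBe^{-c\Theta}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $v_u$ be the row process started from $e_0$. Let $\cE$ be the event that
\[
\int_0^s\psi(\lambda v_u(j))\,du\ge15\log(pn)\qquad\text{for all }\lambda\ne0\text{ and }1\le j<k.
\]
Apply Lemma \ref{active} to coordinate $j-1$. Then apply Lemma \ref{amplify} with $\theta=1/p$ and $A^2=\max\{4,Cp^2\log(pn)/s\}\le p^2$. This gives $\P(\cE^c)\le Cpne^{-c\Theta}$. Revealing the clocks in order and using \eqref{fourier}, we obtain for every $z$
\begin{equation}\label{density}
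\P(v_s=z,\ \cE)\le\P\big(v_s(1)=z(1)\big)\,p^{1-k}\big(1+(pn)^{-14}\big)^k .
\end{equation}

Let $x$ and $\rho$ be the top rows of $X$ and $Y$. The top row of $YX$ is $(xX'^{-1}+\rho)X'$. Multiplication by $X'$ preserves the first entry, so it is enough to study $xX'^{-1}+\rho$. Let $\mu\le Bp^{-k}$ be the conditional law of $xX'^{-1}$ restricted to $\mathcal A$.

Split clock $0$ of $Y$ into two independent clocks of rate $\frac12$, and condition on one of them. Let $\nu$ be the conditional law of the contribution of the other to $\rho$. The difference of two independent samples from $\nu$, averaged over the lower noise, has the law of the top row of $X_s$.

Let $P$ denote averaging over entries $2,\dots,k$. By Cauchy--Schwarz and \eqref{density},
\begin{align*}
\E\|\mu*\nu-P(\mu*\nu)\|_1^2&\le p^k\,\E\big[\|\mu*\nu\|_2^2-\|P(\mu*\nu)\|_2^2\big]\\
&\le p\big[(1+(pn)^{-14})^k-1\big]+B\,\P(\cE^c).
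\end{align*}
The complement of $\mathcal A$ contributes at most $\beta$.
\end{proof}

Let $\mu_t^*$ be the law under which the entries are independent, the superdiagonal entries are distributed as in $X_t$, and all other entries are uniform. If $t\ge(1+\eps)\tab$, the chi-square distance from uniform of each superdiagonal entry is $\sum_{\lambda\ne0}e^{-2t\psi(\lambda)}=O(n^{-1-\eps})$. So $\mu_t^*$ is within $o(1)$ of uniform, and it suffices to compare the law of $X_t$ with $\mu^*_t$.

\begin{proof}[Proof of Proposition \ref{tv}(a)]
Apply Lemma \ref{smooth} to each row, with $X=I$, $B=e^T$, $\beta=0$ and $s=t$. Since $t\ge p^2\log n/40$ and $p\ge C_0\sqrt n$,
\[
\Theta\ge c\,\frac{p^2\log^2n}{\log p}\ge cC_0^2T.
\]
For $C_0$ large, the error in each row is $O(n^{-5})$. The superdiagonal entry of a row is independent of the rows below it. Summing over the rows shows that $X_t$ is within $O(n^{-4})$ of $\mu_t^*$.
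\end{proof}

\subsection{From entropy to flatness}

Now let $p\le C_0\sqrt n$ and $s=\eps T$. Then
\begin{equation}\label{room}
\frac{s}{p^2\log(pn)}\ge\frac{\eps}{4C_0^2}.
\end{equation}
So there is $\eta=\eta(\eps)\in(0,1)$ such that the error in Lemma \ref{smooth} is at most $\beta+2n^{-5}$ whenever $B\le e^{\eta T}$. The next proof applies one random linear form to all the columns in turn, as in extraction from block sources \cite{CG}.

\begin{lemma}\label{flat}
Suppose that the atoms of $X'$ are at most $e^{o(nT)}/|G_k(p)|$. Let $G$ and $Y$ be copies of $X_s$, independent of $X$ and of each other. Then $Z=XGY$ is $(e^{\eta T},O(n^{-4}))$-flat.
\end{lemma}

\begin{proof}
Let $\rho$ be the top row of $G$. The top row of $Z$ is $V+\rho Y'$, where $V$ does not involve clock $0$ of $G$. Let $\cF$ be generated by $Z'$, $V$ and the lower noise of $G$, meaning the noise of its clocks $1,2,\dots$. Given that noise, $\rho$ is independent of $(\cF,Y)$.

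Let $\iota_j$ be the information of column $j$ of $Y'$ given the earlier columns. Let $\iota'_j$ be the same quantity given $\cF$ as well. Outside an event of probability $O(n^{-4})$, the following three bounds hold.

First, $\sum_j\iota'_j\ge\sum_j\iota_j-o(nT)$. Indeed, given the lower noise of $G$, each value of $(Y',Z',V)$ has probability at most $e^{o(nT)}/|G_k(p)|$ times the probability of its value of $Y'$. By \eqref{info}, the value of $(Z',V)$ has probability at least $e^{-2T}/|G_k(p)|$, except with probability $e^{-T}$.

Second, $\iota_j'\le\iota_j+n$ for all $j$, by \eqref{info}.

Third, $\iota_j\ge\eta T/5$ for all $j>\eta n/4+1$. This follows from Lemma \ref{smooth} for columns, applied with $X=I$ to the $\lfloor\eta n/4\rfloor$ entries of column $j$ nearest the diagonal.

Call column $j$ \emph{light} if $\iota'_j\ge\eta T/10$. The terms $\iota_j+n-\iota_j'$ are nonnegative and have sum $o(nT)$. Hence all but at most $\eta n/2$ columns are light.

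Next let $M=\lceil\log n\rceil$. We bound the atoms of $(\rho y_1,\dots,\rho y_M)$ for linearly independent $y_1,\dots,y_M$, given the lower noise of $G$. By \eqref{toprow}, this vector has the form $\sum_ua_uf(u)$ with $f(u)\in\F^M$. By Lemma \ref{active}, outside one exponentially unlikely event, every such $f$ spends time at least $s/25$ off each hyperplane.

From the occupation measure of $f$, repeatedly remove equal mass at the $M$ vectors of a basis, until the support of what remains lies in a hyperplane. The bases removed have total weight at least $s/(25M)$. Fourier inversion, Jensen's inequality over these bases, and \eqref{LO} bound the atoms by
\[
\Big(\frac1p+C\sqrt{\frac Ms}\Big)^M\le\Big(\frac{C_1}p\Big)^M,
\]
where $C_1=C_1(\eps)\ge1$ by \eqref{room}.

Let $\nu_j$ be the law of column $j$ given $\cF$ and the earlier columns, restricted to its light values. Linearly dependent $M$-tuples have $\nu_j^{\otimes M}$-mass at most $Mp^Me^{-\eta T/10}$. So for each $z\in\F$, averaging over $\rho$ gives
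\[
\E\,\nu_j\{y:\rho y=z\}^M\le2(C_1/p)^M .
\]
Put $A=e^7C_1$. By Markov's inequality, except with probability $O(n^{-4})$, we have $\nu_j\{y:\rho y=z\}\le A/p$ for all $j$ and $z$.

Let $\mathcal A$ be the intersection of all these good events. Condition on $\cF$ and $\rho$, and reveal the columns of $Y'$ in order. Sum over the at most $2^n$ possible sets of light columns. The probability that $\mathcal A$ occurs and the top row takes a given value is at most
\[
2^nA^np^{-k+\eta n/2}\le e^{\eta T}p^{-k},
\]
since $p\to\infty$. As $\cF$ determines $Z'$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tv}(b)]
In law, $X_t=Y_1XGY$ with independent factors, where $X$ is a copy of $X_{t-3s}$ and the other three are copies of $X_s$. By the entropy hypothesis, \eqref{info} and Markov's inequality, the event
\[
\iota(X)\ge\log|G_n(p)|-o(nT)
\]
has probability $1-o(1)$ for a suitable error term. Let $\tilde\mu$ be the law of the product conditioned on this event. Its relative entropy with respect to the law $\mu$ of $X_t$ is $o(1)$.

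Under the conditioning, every lower right corner of $X$ satisfies the hypothesis of Lemma \ref{flat}. Reveal the rows of the product from the bottom up, taking in each row first the superdiagonal entry and then the others. By Lemmas \ref{flat} and \ref{smooth}, under $\tilde\mu$ the other entries of each row are conditionally uniform, up to an average error $O(n^{-4})$. By continuity of entropy, their relative entropies with respect to uniform sum to $O(n^{-3}T)=o(1)$.

Under $\mu$, each superdiagonal entry is independent of everything revealed before it, and has the same law as under $\mu_t^*$. So in the chain rule, the superdiagonal terms of the relative entropy of $\tilde\mu$ with respect to $\mu_t^*$ equal those with respect to $\mu$. They therefore sum to $o(1)$ as well.

By Pinsker's inequality, $\tilde\mu$ is within $o(1)$ of both $\mu$ and $\mu^*_t$ in total variation. Hence $d_n(t)\to0$.
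\end{proof}

\end{document}
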